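\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{priorTheorem}{Theorem}
\renewcommand{\thepriorTheorem}{\Alph{priorTheorem}}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

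\title{On Weyl multipliers of rearranged general orthonormal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an arbitrary orthonormal system, with no boundedness assumption, can be rearranged so that $(\log n)^{1/2+\eps}$ is an almost everywhere convergence Weyl multiplier for every $\eps>0$. The result comes from a weak type form of Garsia's conjecture, which we prove with the constant $(\log N)^{1/4+\eps}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\phi_1,\dots,\phi_N$ be an orthonormal system on a measure space $(X,\mu)$. For a linear order $\prec$ on $[N]=\{1,\dots,N\}$ and a vector $a$ with Euclidean norm $|a|$, consider the majorant
\[
M_\prec a=\max_{m}\Big|\sum_{n\preceq m}a_n\phi_n\Big|.
\]
We begin with three known results about it.

\begin{priorTheorem}[Menshov \cite{Men}, Rademacher \cite{Rad}]\label{A}
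For every system with $N\ge2$ and every order,
\begin{equation}\label{MR}
\|M_\prec a\|_2\le c\log N\cdot|a|.
\end{equation}
\end{priorTheorem}

\begin{priorTheorem}[Bourgain \cite{Bou}]\label{B}
If $\mu(X)=1$, $|\phi_n|\le A$ and $N$ is large, then there is an order such that $\|M_\prec a\|_2\le c(A)\log\log N\cdot|a|$ for all $a$.
\end{priorTheorem}

\begin{priorTheorem}[Lewko \cite{Lew}]\label{C}
For every large $N$ there is an orthonormal system of $N$ functions with values $\pm1$ on a probability space, such that every order admits a unit vector $a$ with
\[
\|M_\prec a\|_2\ge c\log\log N,\qquad \mu\big\{M_\prec a>c\sqrt{\log\log N}\big\}\ge c .
\]
\end{priorTheorem}

Kolmogorov asked whether every infinite orthonormal system can be rearranged into a convergence system (see \cite[\S11]{Uly}). Garsia \cite{Gar} conjectured the finite counterpart, namely that in a suitable order \eqref{MR} holds without the logarithm. Both were disproved in \cite{Lew}. There remains the quantitative problem: how much does the best order gain over Theorem \ref{A}? For uniformly bounded systems Theorems \ref{B} and \ref{C} give the answer, and Bourgain's theorem extends to systems bounded in $L^p$ with $p>2$. For a general system we know of no published estimate better than \eqref{MR}.

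A natural benchmark is $\sqrt{\log N}$. Karagulyan \cite{Kar} proved that this factor is valid, in any order, for non-overlapping martingale difference polynomials. By an example of Nikishin and Ulyanov \cite{NiUl}, it cannot be lowered for the Haar system in its worst order. We show that every orthonormal system has an order which beats this benchmark by a power, in the weak norm
\[
\|f\|_{2,\infty}=\sup_{u>0}u\,\mu\{|f|>u\}^{1/2}
\]
that governs almost everywhere convergence.

Let $\cW(N)$ be the least constant such that every orthonormal system of $N$ functions has an order with $\|M_\prec a\|_{2,\infty}\le\cW(N)|a|$ for all $a$. Logarithms are to the base $2$. We write $x\lesssim y$ if $x\le Cy$ with an absolute constant $C$, and $x\lesssim_\eps y$ if $C$ may depend on $\eps$.

\begin{theorem}\label{T1}
For every $\eps>0$ and $N\ge2$ we have $\cW(N)\lesssim_\eps(\log N)^{1/4+\eps}$.
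\end{theorem}

The order is obtained by giving the indices independent random labels of $\lceil\sqrt{\log N}\rceil$ bits and sorting by label. Ties are broken by a deterministic rule that depends on the system. For orders of this kind, which include the uniformly random permutation, the exponent $1/4$ cannot be lowered.

\begin{theorem}\label{T2}
For $N=16^{G^2}-1$, $G=1,2,\dots$, there is an orthonormal system of $N$ functions on a probability space with the following property. Give the indices independent labels, uniformly distributed in $\{0,1\}^{2G}$. With probability tending to $1$ as $G\to\infty$, every order along which the labels are lexicographically non-decreasing admits $a\ne0$ with $\|M_\prec a\|_{2,\infty}\gtrsim(\log N)^{1/4}|a|$.
\end{theorem}

\begin{definition}
An increasing sequence $w(n)$ is a Weyl multiplier for an orthonormal system $\{\phi_n\}_{n\ge1}$ if $\sum a_n\phi_n$ converges a.e.\ whenever $\sum|a_n|^2w(n)<\infty$.
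\end{definition}

By the Menshov--Rademacher theorem, $\log^2n$ is a Weyl multiplier for every system (see \cite{KaSa}). For the systems treated in \cite{Kar} one may take $\log n$. Theorem \ref{T1} has the following consequences.

\begin{corollary}\label{C1}
Every orthonormal system $\{\phi_n\}_{n\ge1}$ has a rearrangement $\{\phi_{\sigma(n)}\}$ for which $(\log n)^{1/2+\eps}$ is a Weyl multiplier for all $\eps>0$. The permutation $\sigma$ maps each block $(2^k,2^{k+1}]$ onto itself.
\end{corollary}

\begin{corollary}\label{C2}
For this rearrangement, every $a\in\ell^2$ and every $\eps>0$,
\[
\sum_{n\le m}a_n\phi_{\sigma(n)}(x)=o\big((\log m)^{1/4+\eps}\big)\quad\text{a.e.}
\]
\end{corollary}

\begin{corollary}\label{C3}
Every orthonormal system of $N\ge2$ functions on a probability space has an order such that $\|M_\prec a\|_p\le c(p,\eps)(\log N)^{1/4+\eps}|a|$ for all $a$, $0<p<2$ and $\eps>0$.
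\end{corollary}

Here is the plan of the proof. A worst coefficient vector supported on a random set is itself random, and has large entropy. If we reveal a small random sample of its entries, few of the others become predictable, and the unpredictable ones form a sum of two martingales (Section \ref{S2}). We use this in two ways. In Section \ref{S3}, repeated sampling of whole blocks shows that $2^d$ random classes of functions can be put together at a cost of about $\sqrt d$, in place of the $d$ given by \eqref{MR}. In Section \ref{S4} we show that a single class costs about $\sqrt{(\log N)/d}$, once its functions are sorted by the distribution of their heights. The two costs agree when $d=\sqrt{\log N}$.

The use of random orders goes back to Garsia and Bourgain. Spread distributions come from \cite{Tal,FKNP}, and their treatment by coding from \cite{Rao}. Predicting a random vector from a sparse sample of its entries is familiar from \cite{Mon}, and is close to the container method \cite{BMS,ST}. Lemma \ref{Ltype} takes the place of the Chang--Wilson--Wolff inequality \cite{CWW} in \cite{Kar}. The proof of Theorem \ref{T2} adapts the classical bad rearrangement of the Haar system \cite{NiUl}.

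\begin{remark}
Theorem \ref{T2} concerns a way of choosing the order and is not a lower bound for $\cW(N)$. The best lower bound we know is $\cW(N)\gtrsim\sqrt{\log\log N}$, from Theorem \ref{C}, and we have not closed this gap. Nor does our argument give the exponent $1/4$ in the strong $L^2$ norm.
\end{remark}

\begin{question}
Is $\cW(N)$ bounded by a power of $\log\log N$?
\end{question}

\section{Spread vectors and sampling}\label{S2}

In Sections \ref{S2}--\ref{S5} the number $N$ is large, and
\[
L=\log N,\quad \ell=\log L,\quad W=\lceil50\ell\rceil,\quad\theta=L^{-20},\quad d_0=\lceil2\log(2e/\theta)\rceil .
\]
We write $\#a$ for the number of nonzero entries of $a$. Of orthonormality we keep only the inequality
\begin{equation}\label{Bes}
\Big\|\sum_n a_n\phi_n\Big\|_2\le|a|,\qquad a\in\R^N.
\end{equation}
The usual proof of Theorem \ref{A} needs nothing more, and gives
\begin{equation}\label{MR2}
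\|M_\prec a\|_2\lesssim\log(2+\#a)\,|a|.
\end{equation}

It is enough to treat real coefficients and real functions, since the real and imaginary parts of complex $\phi_n$ can be placed on two disjoint copies of $X$. We may also assume that
\begin{equation}\label{norm}
|\phi_n|\le N,\qquad\mu(X)\le N.
\end{equation}
Indeed, put $\rho=\max_n|\phi_n|$, discard the set $\{\rho=0\}$, and let $w(x)$ be the integer power of $N$ with $w\le\rho<Nw$. The functions $\phi_n/w$ and the measure $w^2d\mu$ satisfy \eqref{Bes} and \eqref{norm}. Suppose that some order has weak type constant $K$ for them, and let $|a|=1$, $u>0$. Where $w\le uN^{-2}$ we have $M_\prec a\le u$. The set $\{w\ge uN\}$ has $\mu$-measure at most $u^{-2}$. At most three values $w_0$ of $w$ remain, and for each of them $\mu\{M_\prec a>u,\ w=w_0\}\le K^2u^{-2}$. So the original system has constant at most $2K+1$.

Let $\Lambda$ be the set of powers of two in $[N^{-1},N^2]$. For $\lambda\in\Lambda$ define the seminorm
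\[
\|f\|_{(\lambda)}=\lambda\sup_{\mu(E)\le\lambda^{-2}}\int_E|f|\,d\mu .
\]
Then
\begin{equation}\label{weak}
\|M_\prec a\|_{2,\infty}\le|a|+2\max_{\lambda\in\Lambda}\|M_\prec a\|_{(\lambda)}.
\end{equation}
To see this, let $|a|=1$ and let $E=\{M_\prec a>u\}$ be nonempty, so that $u\le N^{3/2}$. If $\mu(E)\le N^{-3}$, then $u\mu(E)^{1/2}\le1$. Otherwise take $\lambda\in\Lambda$ with $\lambda^{-2}/4<\mu(E)\le\lambda^{-2}$.

For a random vector $a$ we put $\|a\|=(\E|a|^2)^{1/2}$. For a random function $F$, the symbol $\|F\|_q$ means the norm in $L^q(\PP\times\mu)$. By H\"older's inequality,
\begin{equation}\label{Hol}
\E\|F\|_{(\lambda)}\le\min\big(\lambda\|F\|_1,\ \|F\|_2,\ \lambda^{-1/2}\|F\|_4\big).
\end{equation}

Fix $\kappa\in\{0,\dots,W-1\}$ and put $\alpha_j=2^{-\kappa-jW}$ and $k_j=\alpha_j^{-2}$ for integers $j$. Thus
\[
k_0\ge1,\qquad k_j\ge L^{100}k_{j-1}.
\]
We call $a\in\R^N$ \emph{regular} if $|a|\le1$ and every nonzero entry equals $\pm\alpha_j$ for some $j\ge1$ with $\alpha_j\ge1/N$. There are at most $L$ such $j$, and sums over $j$ run over them. The \emph{level} $a^j$ consists of the entries of modulus $\alpha_j$, so $\#a^j=k_j|a^j|^2\le k_j$.

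\begin{lemma}\label{Lreg}
Let $S\subset[N]$ and $K\ge1$. Let $P$ be a seminorm on $\R^N$ such that $P(a)\le\|M_\prec a\|_2$ for some order. If, for every $\kappa$, $P\le K$ on the regular vectors supported in $S$, then $P(a)\lesssim\ell K|a|$ for all $a$ supported in $S$.
\end{lemma}

\begin{proof}
Let $|a|=1$. Binary expansion of the entries gives $a=\sum_{i\ge0}2^{-i}v_i$, where $|v_i|\le1$, $\supp v_i\subset S$, and the nonzero entries of $v_i$ are signed powers of two. Fewer than $4^W$ entries of $v_i$ exceed $2^{-W}$ in modulus, and those below $1/N$ form a vector of norm at most $N^{-1/2}$. By \eqref{MR2} these two pieces contribute $O(\ell)$. The rest is a sum of $W$ regular vectors, one for each $\kappa$.
\end{proof}

A random regular vector $a$ (with $\kappa$ fixed) is \emph{$d$-spread} if
\[
\PP(T\subset\supp a)\le N2^{-d|T|}\qquad\text{for all }T\subset[N].
\]
A \emph{part} of $a$ is a vector obtained by replacing some entries with zeros, according to any random rule. Every part of a $d$-spread vector is $d$-spread.

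\begin{lemma}\label{Ltr}
Let $P$ be a function on $\R^N$ such that $\E P(a)\le K$ for every $d$-spread $a$. Let $S$ contain each index independently with probability $2^{-d}$. Then, with probability at least $1-1/N$, we have $P\le K$ on all regular vectors supported in $S$.
\end{lemma}

\begin{proof}
On the exceptional event choose a regular $a$ supported in $S$ with $P(a)>K$. If this event had probability at least $1/N$, then $a$, conditioned on it, would be $d$-spread. This is a contradiction.
\end{proof}

Let $H$ denote Shannon entropy in bits. We use its subadditivity, the chain rule, and the fact that conditioning does not increase it. If $v$ is a part of a $d$-spread vector $a$, and $\xi$ is a random variable independent of $a$, then $\PP(v=v_0\mid\xi)\le N2^{-d\#v_0}$ for every $v_0$. Hence
\begin{equation}\label{E1}
H(v\mid\xi)\ge d\,\E\#v-L.
\end{equation}
In the other direction, every random regular vector $v$ satisfies
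\begin{equation}\label{E2}
\sum_nH(v_n)\lesssim L(\E\#v+1).
\end{equation}
Indeed, an entry which is nonzero with probability $\pi$ has entropy at most $\pi\log(2eL/\pi)\le\pi\log(2eLN)+1/N$.

We now describe the main construction. Let $v$ be a random vector with entries in $\{0,\pm\alpha\}$, supported in the union of consecutive intervals $J_1<\dots<J_m$. Let $\cH$ be a $\sigma$-algebra and $0<p\le1$. Let $\xi_1,\dots,\xi_m$ be independent variables with values in $\{0,1\}$ and mean $p$, independent of $(v,\cH)$. Put
\[
\cG_i=\sigma\big(\cH,\ \xi_{i'},\ \xi_{i'}v\one_{J_{i'}}:\ i'<i\big),\qquad\cG=\cG_m.
\]
For $n\in J_i$ define $\pi_n=\PP(v_n\ne0\mid\cG_i)$ and
\[
u_n=v_n\one_{\{\pi_n\ge\theta\}},\qquad e_n=\E(v_n-u_n\mid\cG_i),\qquad b_n=v_n-u_n-e_n.
\]
We call $v=u+e+b$ the \emph{sampling decomposition}. Here $u$ is a part of $v$, and
\begin{equation}\label{bprop}
\E(b_n\mid\cG_i)=0,\qquad\E(b_n^2\mid\cG_i)\le\E(v_n^2\mid\cG_i),\qquad\E|b_n|\le2\E|v_n|.
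\end{equation}

\begin{lemma}\label{Lsam}
The sampling decomposition has the following properties.
\begin{enumerate}
\item[(a)] $\|e\|\le L^{-10}\|v\|$ and $H(u\mid\cG)\le\frac{d_0}2\E\#u$.
\item[(b)] Suppose that $v$ is a part of a $d$-spread vector $a$ with $d\ge d_0$, and that $\cG\subset\sigma(U,\xi)$, where $\xi$ is independent of $a$. Then $\E\#u\le\frac2d\big(H(U\mid\xi)+L\big)$.
\item[(c)] Let $c_n$ be bounded and $\cH$-measurable, $Z_i=\sum_{n\in J_i}c_nb_n$ and $Z^*=\max_i|Z_1+\dots+Z_i|$. Then $\E(Z^*)^2\le16p^{-1}\E\sum_iZ_i^2$.
\item[(d)] If in \textup{(c)} the $J_i$ are single points, then
\[
\E(Z^*)^2\le16p^{-1}\E\sum_nc_n^2v_n^2,\qquad\E(Z^*)^4\lesssim p^{-4}\E\Big(\sum_nc_n^2v_n^2\Big)^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Given $\cG_i$, the variable $v_n-u_n$ is nonzero with probability less than $\theta$. By the Cauchy--Schwarz inequality, $e_n^2\le\theta\E(v_n^2\mid\cG_i)$. Given $\cG_i$, the variable $u_n$ vanishes if $\pi_n<\theta$. Otherwise its entropy is at most $\pi_n\log(2e/\pi_n)\le\pi_nd_0/2$. Take expectations and sum over $n$.

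(b) By \eqref{E1} and (a), $d\,\E\#u-L\le H(u\mid\xi)\le H(U\mid\xi)+\frac d2\E\#u$.

(c) Write
\[
Z_i=\frac{\xi_i}pZ_i+\Big(1-\frac{\xi_i}p\Big)Z_i .
\]
The first term is $\cG_{i+1}$-measurable and has mean zero given $\cG_i$. The second terms are martingale differences for the filtration $\sigma(v,\cH,\xi_1,\dots,\xi_i)$, because $Z_i$ does not depend on $\xi_i,\xi_{i+1},\dots$. Both multipliers are independent of $Z_i$ and have second moment at most $1/p$. Apply Doob's inequality to each of the two martingales.

(d) The first estimate follows from (c) and \eqref{bprop}. Both multipliers are bounded by $1/p$, so the Burkholder--Davis--Gundy inequality \cite{Bur} gives $\E(Z^*)^4\lesssim p^{-4}\E(\sum Z_i^2)^2$. Next, $b_n^2\le2v_n^2+2\E(v_n^2\mid\cG_i)$ for $J_i=\{n\}$. It remains to use the dual form of Doob's inequality,
\[
\E\Big(\sum_i\E(V_i\mid\cG_i)\Big)^2\le4\,\E\Big(\sum_iV_i\Big)^2,\qquad V_i\ge0.\qedhere
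\]
\end{proof}

\begin{lemma}\label{Ltype}
Martingale differences $Z_j$ with values in $\R^m$ satisfy
\[
\E\Big|\sum_jZ_j\Big|_{\ell^\infty}^2\lesssim\log(2m)\sum_j\E|Z_j|_{\ell^\infty}^2 .
\]
\end{lemma}

This is the standard inequality $\E|\sum Z_j|_{\ell^q}^2\le(q-1)\sum\E|Z_j|_{\ell^q}^2$, $q\ge2$ (see \cite{Pin}), taken with $q=2+\log m$.

\section{Majorants over few blocks}\label{S3}

In this section the order of $[N]$ is arbitrary but fixed. Let $\cD_0=\{[N]\},\cD_1,\cD_2,\dots$ be partitions into intervals, each member of $\cD_s$ being the union of at most two members of $\cD_{s+1}$. Put
\[
M_{s,m}a=\Bigg(\sum_{I\in\cD_s}\ \max_{J\in\cD_{s+m},\,J\subset I}\Big|\sum_{n\in I,\ n<J}a_n\phi_n\Big|^2\Bigg)^{1/2},
\]
where $n<J$ means that $n$ precedes all of $J$. At each point this is a seminorm in $a$, and it increases with $m$. Minkowski's inequality and \eqref{Bes} give
\begin{equation}\label{sub}
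M_{s,m+m'}a\le M_{s,m}a+M_{s+m,m'}a,\qquad\|M_{s,m}a\|_2\le m|a|.
\end{equation}
For spread vectors the factor $m$ can be replaced, essentially, by $\sqrt m$.

\begin{proposition}\label{P1}
Let $0<\eps\le1/4$ and $1\le m\le L^{2/3}$. Every $d_0$-spread vector $a$ satisfies $\|M_{0,m}a\|_2\lesssim_\eps L^{2\eps}\sqrt m$.
\end{proposition}

We first show that different levels behave like martingale differences.

\begin{lemma}\label{Llev}
If $a$ is $d_0$-spread and $m\le L$, then
\[
\|M_{s,m}a\|_2\lesssim\sqrt m\Big(\sum_j\|M_{s,m}a^j\|_2^2\Big)^{1/2}+L^{-8}.
\]
\end{lemma}

\begin{proof}
Let $U_j=a^1+\dots+a^{j-1}$ and $\hat a^j=\E(a^j\mid U_j)$. By \eqref{E2}, $H(U_j)\lesssim Lk_{j-1}$. Take the sampling decomposition of $a^j$ with the single interval $[N]$ and $\cH=\cG=\sigma(U_j)$. Lemma \ref{Lsam}(b) gives $\|u\|^2\lesssim Lk_{j-1}/k_j\le L^{-99}$. Therefore $\|\hat a^j\|\le\|u\|+\|e\|\lesssim L^{-10}$, and by \eqref{sub} the vectors $\hat a^j$ together contribute $O(L^{-8})$.

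The vectors $a^j-\hat a^j$ are martingale differences. For each $x\in X$ and $I\in\cD_s$ apply Lemma \ref{Ltype} to the at most $2^m$ partial sums that occur in the maximum. Then sum over $I$, integrate in $x$, and note that $\|M_{s,m}\hat a^j\|_2\le\|M_{s,m}a^j\|_2$ by Jensen's inequality.
\end{proof}

Put $Q=\lceil L^\eps\rceil$ and $R=\lceil21/\eps\rceil$. The next lemma cuts a range of scales into $Q$ windows. It says that an entry can be troublesome in only boundedly many of them.

\begin{lemma}\label{Lwin}
Let $a=a^j$ be a $d_0$-spread vector with a single level. Let $m'\le L$ and $s_i=s+im'$. On an enlarged probability space there are random sets $E_1,\dots,E_Q\subset\supp a$ such that no index lies in more than $R$ of them and
\[
\|M_{s_{i-1},m'}(a\one_{E_i^c})\|_2\lesssim_\eps Q\|a\|+L^{-9},\qquad i=1,\dots,Q.
\]
\end{lemma}

\begin{proof}
Let $p=1/(2Q^2)$. We construct the sets in the order $i=Q,Q-1,\dots,1$. Let $c_i(n)$ be the number of $i'>i$ with $n\in E_{i'}$. At step $i$, for every $0\le r<R$ and every $I\in\cD_{s_{i-1}}$, take the sampling decomposition of
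\[
v=a\one_{I\cap\{c_i=r\}}
\]
with respect to the intervals $J\in\cD_{s_i}$, $J\subset I$. Each decomposition uses new independent variables $\xi_J$ of mean $p$, and $\cH$ is generated by the variables of the steps $i'>i$. Let $E_i$ be the union of the supports of all the resulting vectors $u$. An index with $c_i(n)=R$ is never chosen again, so $c_0\le R$.

The vector $a\one_{E_i^c}$ is the sum of $a\one_{\{c_i=R\}}$ and of all the vectors $b$ and $e$ of step $i$. Fix $r$. Apply Lemma \ref{Lsam}(c) with $c_n=\phi_n(x)$, integrate in $x$, and use \eqref{Bes} and \eqref{bprop}. This gives
\[
\Big\|M_{s_{i-1},m'}\sum_Ib\Big\|_2^2\le16p^{-1}\|a\|^2=32Q^2\|a\|^2 .
\]
By \eqref{sub} and Lemma \ref{Lsam}(a), the vector $\sum_Ie$ contributes at most $L^{-9}$. So it remains to prove that
\begin{equation}\label{last}
\|a\one_{\{c_i=R\}}\|\lesssim L^{-10}.
\end{equation}

Let $\xi$ be the collection of all sampling variables. For $0\le r\le R$ and $0\le i\le Q$ put
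\[
v^{r,i}=a\one_{\{c_i\ge r\}},\qquad n_r(i)=\E\#v^{r,i},\qquad H_r(i)=\sum_{J\in\cD_{s_i}}H(v^{r,i}\one_J\mid\xi),
\]
and $h_r=\max_iH_r(i)$. By \eqref{E2}, $h_0\lesssim Lk_j$. By \eqref{E1} and subadditivity,
\begin{equation}\label{nH}
d_0\,n_r(i)\le H_r(i)+L.
\end{equation}

Let $r\ge1$ and $I\in\cD_{s_{i-1}}$. Then $v^{r,i-1}\one_I=v^{r,i}\one_I+u$, where $u$ comes from the decomposition of $(v^{r-1,i}-v^{r,i})\one_I$ at step $i$. The $\sigma$-algebra $\cG$ of this decomposition is determined by $\xi$ and by the vectors $v^{r,i}\one_J$ and $\xi_Jv^{r-1,i}\one_J$ with $J\subset I$. The vector $v^{r-1,i}$ depends only on $a$ and on the variables of the steps $i'>i$, so
\[
H(\xi_Jv^{r-1,i}\one_J\mid\xi)=p\,H(v^{r-1,i}\one_J\mid\xi).
\]
Using the chain rule and Lemma \ref{Lsam}(a), and summing over $I$, we obtain
\[
H_r(i-1)\le H_r(i)+pH_{r-1}(i)+\frac{d_0}2\big(n_r(i-1)-n_r(i)\big).
\]
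Since $H_r(Q)=n_r(Q)=0$, summation over the steps and \eqref{nH} give
\[
H_r(i)\le pQh_{r-1}+\frac{d_0}2n_r(i)\le pQh_{r-1}+\frac12\big(H_r(i)+L\big).
\]
Thus $h_r\le h_{r-1}/Q+L$. As $Q^R\ge L^{21}$ and $k_j\ge L^{100}$, it follows that $h_R\lesssim L^{-20}k_j$. By \eqref{nH} also $n_R(i)\lesssim L^{-20}k_j$, which is \eqref{last}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
We prove by induction on $t$ that, for $m=Q^t\le L$, all $s$ and all $d_0$-spread $a$,
\begin{equation}\label{ind}
\|M_{s,m}a\|_2\le A_t\sqrt m\,\|a\|+B_t,
\end{equation}
where $A_0=1$, $B_0=0$ and
\[
A_t=\sqrt R\,A_{t-1}+C_\eps Q^{3/2},\qquad B_t=Q(B_{t-1}+C_\eps L^{-8}).
\]
The case $t=0$ is contained in \eqref{sub}. For $t\ge1$ put $m'=m/Q$, apply Lemma \ref{Lwin} to every level, and let $E_i$ be the union over the levels of the corresponding sets. The vectors $a\one_{E_i}$ and $a\one_{E_i^c}$ are $d_0$-spread. Lemmas \ref{Llev} and \ref{Lwin} give
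\[
\|M_{s_{i-1},m'}(a\one_{E_i^c})\|_2\le C_\eps\big(Q\sqrt{m'}\,\|a\|+L^{-8}\big).
\]
To $a\one_{E_i}$ we apply the induction hypothesis, noting that $\sum_i\|a\one_{E_i}\|\le\sqrt{QR}\,\|a\|$. Since $M_{s,m}a\le\sum_iM_{s_{i-1},m'}a$, we get \eqref{ind}.

We have $t\le1/\eps$, so $A_t\lesssim_\eps Q^{3/2}$ and $B_t\lesssim_\eps mL^{-8}$. Finally, an arbitrary $m\le L^{2/3}$ is rounded up to a power of $Q$. This power is at most $Qm\le L$.
\end{proof}

\section{The profile order}\label{S4}

Choose powers of two $Y$ and $\eta$ with $6L\le Y<12L$ and $N^{-2}\le\eta<2N^{-2}$. By \eqref{norm}, for each $n$ the sets
\[
X_n(0)=\{|\phi_n|\le\eta\},\qquad X_n(y)=\{2^{y-1}\eta<|\phi_n|\le2^y\eta\},\quad1\le y<Y,
\]
form a partition of $X$. For a dyadic interval $\Delta\subset\{0,\dots,Y-1\}$ put
\[
X_n(\Delta)=\bigcup_{y\in\Delta}X_n(y),\qquad q_n(\Delta)=\int_{X_n(\Delta)}\phi_n^2\,d\mu .
\]
For $r=2,4,8,\dots,Y$ let $\Sigma_n(r)$ be the family of all $\Delta$ with $q_n(\Delta)>1/r$. It contains fewer than $r$ intervals of each length.

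Fix a linear order on the families of dyadic intervals. Sort the indices $n$ lexicographically by
\[
\big(\Sigma_n(2),\Sigma_n(4),\dots,\Sigma_n(Y)\big),
\]
breaking ties arbitrarily. We call this the \emph{profile order}. An \emph{$r$-block} is a maximal set of indices on which $\Sigma_n(2),\dots,\Sigma_n(r)$ are constant. Every $r$-block is an interval in the profile order. Since $\Sigma_n(r)$ has $O(r\ell)$ members, chosen among fewer than $2Y$ intervals, there are at most $2^{Cr\ell^2}$ $r$-blocks.

From now on the functions are numbered in the profile order, and $M$ denotes the corresponding majorant.

\begin{proposition}\label{P2}
Let $d_0\le d\le L$ and $\lambda\in\Lambda$. Every $d$-spread vector $a$ satisfies
\[
\E\|Ma\|_{(\lambda)}\lesssim\ell^4\sqrt{L/d}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1. Reduction to martingale differences.}
Let $p=cd/L$, where $c>0$ is a small absolute constant. Take variables $\zeta_n$ uniform on $[0,1]$, and variables $\xi^j_n\in\{0,1\}$ of mean $p$, all independent of each other and of $a$. For $j\ge0$ put
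\[
w^j_n=a_n\one_{\{\zeta_n\le k_ja_n^2\}},\qquad\cF_j=\sigma(\zeta,w^j,\xi^1,\dots,\xi^j).
\]
Thus $w^j$ contains the levels $1,\dots,j$ and a sample of the later ones, and $\E\#w^j\le k_j$. The $\cF_j$ increase with $j$.

Let $a^j=u^j+e^j+b^j$ be the sampling decomposition with one-point intervals, variables $\xi^j_n$ and $\cH=\cF_{j-1}$. Then $b^j$ is $\cF_j$-measurable and
\begin{equation}\label{md}
\E(b^j\mid\cF_{j-1})=0.
\end{equation}
Apply Lemma \ref{Lsam}(b), with $U=\big(w^{j-1},(\xi^j_na^j_n)_n\big)$ and with all the $\zeta_n,\xi^i_n$ in the role of $\xi$. By \eqref{E2},
\[
\E\#u^j\lesssim\frac Ld\big(k_{j-1}+p\,\E\#a^j\big).
\]
For small $c$ this gives $\|u^j\|^2\le\frac14\|a^j\|^2+CL^{-99}$. Write $u,e,b$ for the sums over $j$. Then $u$ is $d$-spread and $\|u\|\le\frac12\|a\|+CL^{-49}$. Also $\|Me\|_2\lesssim L^{-8}$, by \eqref{MR2} and Lemma \ref{Lsam}(a). We shall prove that
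\begin{equation}\label{goal}
\E\|Mb\|_{(\lambda)}\lesssim\ell^3p^{-1/2}.
\end{equation}
This suffices. Indeed, we may repeat the decomposition with $u$ in place of $a$. After $\lceil\ell\rceil$ repetitions the remaining vector has norm $O(1/L)$, and \eqref{MR2} applies to it.

\smallskip
\emph{Step 2. Cutting the functions by height.}
Define the integer $y_j$ by $2^{y_j}\eta=\lambda/\alpha_j$. Then $2W\le y_j<Y$ and $y_{j+1}=y_j+W$. The heights above $\lambda/\alpha_j$ are estimated in $L^1$. By \eqref{bprop},
\[
\lambda\,\E\int\sum_{j,n}|b^j_n||\phi_n|\one_{\{|\phi_n|>\lambda/\alpha_j\}}\,d\mu\le2\sum_{j,n}\alpha_j\E|a^j_n|\le2 .
\]
The other heights correspond to $y\in\{0,\dots,y_j\}$. Split this set into its $2W$ largest points and the interval $\{0,\dots,y_j-2W\}$, and split the latter into dyadic intervals of distinct lengths. We obtain $O(\ell)$ \emph{layers}. A layer assigns to each $j$ at most one dyadic interval $\Delta_j$, whose length does not depend on $j$. There are two types:
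\begin{enumerate}
\item[(I)] $\Delta_j=\{y_j-i\}$ with a fixed $0\le i<2W$;
\item[(II)] $\Delta_j\subset\{0,\dots,y_j-2W\}$.
\end{enumerate}
Fix a layer. A \emph{group} is a maximal set of levels $j$ with the same $\Delta_j$. In type (I) every group is a single level. In type (II), if $j_0$ is the least element of the group of $j$, then
\begin{equation}\label{low}
|\phi_n|\le\lambda/\alpha_{j_0-2}\quad\text{on }X_n(\Delta_j).
\end{equation}

Fix also $r\in\{2,4,\dots,Y\}$. Put $\psi^j_n=\phi_n\one_{X_n(\Delta_j)}$ if
\[
1/r<q_n(\Delta_j)\le2/r,
\]
the lower bound being dropped when $r=Y$. In all other cases put $\psi^j_n=0$. Then $\|\psi^j_n\|_2^2\le2/r$. Moreover,
\begin{equation}\label{few}
\text{on each $r$-block, $\psi^j_n$ vanishes for all $j$ outside at most $r$ groups.}
\end{equation}
For $r<Y$ this holds because $\Delta_j$ must lie in $\Sigma_n(r)$, which is constant on the block. For $r=Y$ there are at most $Y$ groups altogether.

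For an interval $I\subset[N]$ write
\[
G_j(I)=\sum_{n\in I}b^j_n\psi^j_n,\qquad G_j^*(I)=\max_t|G_j(I\cap[1,t])|.
\]
By Lemma \ref{Lsam}(d), every non-random partition $\cP$ of $[N]$ into intervals satisfies
\begin{equation}\label{one}
\sum_{I\in\cP}\|G_j^*(I)\|_2^2\le\frac{32}{pr}\|a^j\|^2 .
\end{equation}
There are $O(\ell^2)$ choices of the layer and of $r$. So \eqref{goal} will follow from
\begin{equation}\label{goal2}
\E\Big\|\max_t\Big|\sum_jG_j([1,t])\Big|\Big\|_{(\lambda)}\lesssim\ell\,p^{-1/2}.
\end{equation}

\smallskip
\emph{Step 3. In type \textup{(II)}, few values of $t$ matter, and they are known in advance.}
Let $j$ belong to a group of type (II) with least element $j_0$. We claim that for each $x$ there is an $\cF_{j_0-1}$-measurable partition $\cP_j(x)$ of $[N]$ into $O(L^{60})$ intervals, such that the function $\omega_j(x)=\max_{I\in\cP_j(x)}G_j^*(I)(x)$ satisfies
\begin{equation}\label{osc}
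\E\|\omega_j\|_{(\lambda)}\lesssim L^{-6}.
\end{equation}

Put $p'=k_{j_0-1}/k_j$ and
\[
z_n=\big(a^j_n\psi^j_n(x)\big)^2,\qquad\bar z_n=\E(z_n\mid\cF_{j_0-1}),\qquad\tilde z_n=z_n\one_{\{\zeta_n\le p'\}}/p'.
\]
Write $z(D)=\sum_{n\in D}z_n$, and similarly for $\bar z$ and $\tilde z$. Note that $\int\E z([N])\,d\mu\le1$. By \eqref{low},
\[
z_n\le\lambda^2k_{j_0-2}/k_j\le p'\lambda^2L^{-100}.
\]
The variables $\tilde z_n$ are $\cF_{j_0-1}$-measurable. Hence, for every non-random set $D$,
\begin{equation}\label{var}
\E\big(z(D)-\bar z(D)\big)^2\le\E\big(z(D)-\tilde z(D)\big)^2\le\frac1{p'}\E\sum_{n\in D}z_n^2\le\lambda^2L^{-100}\,\E z(D).
\end{equation}

Call $x$ heavy if $\bar z([N])>\lambda^2L^{30}$, and light otherwise. For heavy $x$ let $\cP_j(x)=\{[N]\}$. The expected measure of the heavy set is at most $\lambda^{-2}L^{-30}$, and $p^{-1}\lesssim L$. So \eqref{one} and the Cauchy--Schwarz inequality give
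\[
\lambda\|\omega_j\one_{\rm heavy}\|_1\lesssim L^{-14}.
\]

Let $x$ be light. Since $\bar z_n\le\lambda^2L^{-100}$, a greedy choice gives a partition $\cP_j(x)$ into $O(L^{60})$ intervals with $\bar z(I)\le\lambda^2L^{-30}$. Each of them is a disjoint union of $O(L)$ dyadic intervals of $[N]$. Therefore
\[
\sum_{I\in\cP_j(x)}z(I)^2\lesssim\lambda^2L^{-30}\bar z([N])+L\sum_{D\text{ dyadic}}\big(z(D)-\bar z(D)\big)^2 .
\]
By \eqref{var}, the right side has expectation $O(\lambda^2L^{-30}\E z([N]))$. The partition is $\cF_{j-1}$-measurable, so the fourth moment estimate of Lemma \ref{Lsam}(d) applies to each of its intervals. Summing over the intervals and integrating in $x$, we get
\[
\|\omega_j\one_{\rm light}\|_4^4\lesssim p^{-4}\lambda^2L^{-30}\lesssim\lambda^2L^{-26}.
\]
In view of \eqref{Hol}, this proves \eqref{osc}.

\smallskip
\emph{Step 4. Proof of \eqref{goal2}.}
Let $t$ lie in the $r$-block $P$, and let $P^-$ be the set of indices preceding $P$. Then
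\begin{equation}\label{split}
\sum_jG_j([1,t])=\sum_jG_j(P^-)+\sum_jG_j(P\cap[1,t]).
\end{equation}
There are at most $2^{Cr\ell^2}$ blocks. By \eqref{md}, Lemma \ref{Ltype} and \eqref{one},
\[
\Big\|\max_P\Big|\sum_jG_j(P^-)\Big|\Big\|_2^2\lesssim r\ell^2\sum_j\|G_j^*([N])\|_2^2\lesssim\frac{\ell^2}p .
\]

We turn to the last sum in \eqref{split}. For a group $g=\{j\}$ of type (I), put $V_{g,P}=G_j^*(P)$ and $\omega_j=0$. For a group $g$ of type (II), let $\cT_g(x)$ consist of $0$ and the right endpoints of the intervals of $\cP_j(x)$, $j\in g$. Put
\[
V_{g,P}=\max_{t'\in\cT_g(x)}\Big|\sum_{j\in g}G_j(P\cap[1,t'])\Big|.
\]
The set $\cT_g(x)$ has $O(L^{61})$ elements and is $\cF_{j_0-1}$-measurable, where $j_0=\min g$. So \eqref{md} and Lemma \ref{Ltype} give
\begin{equation}\label{V}
\|V_{g,P}\|_2^2\lesssim\ell\sum_{j\in g}\|G_j^*(P)\|_2^2,
\end{equation}
and this is trivially true in type (I) as well.

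In type (II), let $t'$ be the largest point of $\cT_g(x)$ not exceeding $t$. For each $j\in g$ the interval $P\cap(t',t]$ lies in a single member of $\cP_j(x)$, whence $|G_j(P\cap(t',t])|\le2\omega_j$. By \eqref{few}, at most $r$ of the $V_{g,P}$ are nonzero for a given $P$. Thus, in both types,
\[
\Big|\sum_jG_j(P\cap[1,t])\Big|\le\sum_gV_{g,P}+2\sum_j\omega_j\le\Big(r\sum_{g,P'}V_{g,P'}^2\Big)^{1/2}+2\sum_j\omega_j,
\]
where $P'$ runs over all $r$-blocks. The right side does not depend on $t$. By \eqref{V} and \eqref{one}, its first term has $L^2$ norm $O(\sqrt{\ell/p})$. By \eqref{osc}, the second contributes $O(L^{-5})$. This proves \eqref{goal2}.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S5}

We may assume that $\eps\le1/4$ and, by Theorem \ref{A}, that $N$ is large. Make the reductions of Section \ref{S2} and number the functions in the profile order. Put $d=\lceil\sqrt L\rceil>d_0$ and $m=d-d_0$. Give the indices independent, uniformly distributed labels
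\[
\tau_n=(\tau_n',\tau_n'')\in\{0,1\}^{d_0}\times\{0,1\}^m .
\]
Let $\prec$ sort the indices lexicographically by label, keeping the profile order among equal labels. Put
\[
S_t=\{n:\tau_n=t\},\qquad S'_{t'}=\{n:\tau'_n=t'\}.
\]
The set $\{n:n\preceq n_0\}$ is the union of three pieces:
\begin{enumerate}
\item[(i)] the sets $S'_{t'}$ with $t'<\tau'_{n_0}$;
\item[(ii)] the indices $n\in S'_{\tau'_{n_0}}$ with $\tau''_n<\tau''_{n_0}$;
\item[(iii)] an initial segment of $S_{\tau_{n_0}}$ in the profile order.
\end{enumerate}
Accordingly $M_\prec a\le F_1+F_2+F_3$, where $F_1,F_2,F_3$ are the majorants of the sums over these pieces.

There are $2^{d_0}$ sets $S'_{t'}$, so \eqref{sub} gives $\|F_1\|_2\le d_0|a|$ for any labels.

To estimate $F_2$, condition on all the $\tau''_n$. Order $[N]$ by $\tau''_n$, and let $\cD_s$ be the partition according to the first $\min(s,m)$ bits of $\tau''_n$. Each $S'_{t'}$ contains the indices independently with probability $2^{-d_0}$. Apply Proposition \ref{P1} and Lemma \ref{Ltr} for all $t'$ and $\kappa$, and then Lemma \ref{Lreg}. Outside an event of probability at most $2^{d_0}W/N$, we have for all $a$ and $t'$
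\[
\|M_{0,m}(a\one_{S'_{t'}})\|_2\lesssim_\eps\ell L^{1/4+2\eps}|a\one_{S'_{t'}}|.
\]
Since $F_2^2\le\sum_{t'}\big(M_{0,m}(a\one_{S'_{t'}})\big)^2$, it follows that $\|F_2\|_2\lesssim_\eps\ell L^{1/4+2\eps}|a|$.

Each $S_t$ contains the indices independently with probability $2^{-d}$. Apply Proposition \ref{P2} and Lemma \ref{Ltr} for all $t$, $\kappa$ and $\lambda$, and then Lemma \ref{Lreg} and \eqref{weak}. Outside an event of probability at most $2^dW(3L+1)/N$, we have for all $a$ and $t$
\[
\|M(a\one_{S_t})\|_{2,\infty}\lesssim\ell^5L^{1/4}|a\one_{S_t}|.
\]
Hence, for every $u>0$,
\[
\mu\{F_3>u\}\le\sum_t\mu\{M(a\one_{S_t})>u\}\lesssim\ell^{10}L^{1/2}|a|^2u^{-2}.
\]

The two exceptional probabilities tend to zero. So there is a choice of labels for which $\|M_\prec a\|_{2,\infty}\lesssim_\eps L^{1/4+3\eps}|a|$ for all $a$. As $\eps$ is arbitrary, the theorem follows.\qed

\section{Proof of Theorem \ref{T2}}

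Let $V=\mathbb F_2^{4G}$ and $B=|V|=16^G$, and give $X=V^G$ the uniform probability measure. For $1\le g\le G$, $w\in V^{g-1}$ and $\nu\in V\setminus\{0\}$ put
\[
\phi_{w,\nu}(x)=B^{(g-1)/2}\,\one_{\{(x_1,\dots,x_{g-1})=w\}}\,(-1)^{\nu\cdot x_g}.
\]
These $B^G-1=N$ functions are orthonormal. Read the labels as words of length $G$ in the letters $0,1,2,3$. Outside an event of probability at most
\[
G\,B^G4^G\exp\big(-(B-1)4^{-G}\big)\to0,
\]
the following holds. For each $w\in V^{g-1}$ and each word of length $g$, some index $(w,\nu)$ has a label beginning with that word.

Assume this. We define words $t(w)$ and elements $\nu(w)$ recursively, starting with the empty word for the empty $w$. Choose $\nu(w)$ so that the label of $(w,\nu(w))$ begins with $t(w)$ followed by the letter $1$. For $v\in V$, obtain $t(w,v)$ from $t(w)$ by appending the letter $3$ if $\nu(w)\cdot v=0$, and the letter $0$ otherwise. Give $\phi_{w,\nu(w)}$ the coefficient $B^{-(g-1)/2}$, and all other functions the coefficient zero. Then $|a|^2=G$.

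At a point $x$ exactly $G$ terms are nonzero, one for each $g$, and they equal $\pm1$. Such a term has label smaller than $t(x)$ if and only if it equals $+1$. The indices with label smaller than $t(x)$ form an initial segment of the order. So $M_\prec a(x)$ is at least the number of terms equal to $+1$. This number has the binomial distribution with parameters $G$ and $1/2$, and is at least $G/2$ with probability at least $1/2$. Hence $\|M_\prec a\|_{2,\infty}\ge\sqrt{G/8}\,|a|$, while $\log N\le4G^2$.\qed

\section{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{C1}]
For $k\ge1$, arrange the functions of the block $(2^k,2^{k+1}]$ in an order whose weak type constant is at most $\cW(2^k)$. This defines $\sigma$, independently of $\eps$. Suppose that $\sum|a_n|^2(\log n)^{1/2+\eps}<\infty$, and let $A_k$ be the sum of $|a_n|^2$ over the $k$th block. Then $\sum k^{1/2+\eps}A_k<\infty$.

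The sums of $a_n\phi_{\sigma(n)}$ over the blocks are orthogonal, and $\sum A_k\log^2k<\infty$. By the Menshov--Rademacher theorem, the partial sums of the series with indices $2^k$ converge a.e. Let $\delta_k$ be the majorant of the partial sums inside the $k$th block. For every $u>0$, Theorem \ref{T1} gives
\[
\sum_k\mu\{\delta_k>u\}\lesssim_\eps u^{-2}\sum_kk^{1/2+\eps}A_k<\infty .
\]
By the Borel--Cantelli lemma $\delta_k\to0$ a.e., so the series converges a.e.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
By Corollary \ref{C1}, the series with coefficients $a_n(\log(n+1))^{-1/4-\eps}$ converges a.e. Apply Kronecker's lemma.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C3}]
On a probability space, $\|f\|_p\le c(p)\|f\|_{2,\infty}$ for $0<p<2$. Take an order whose weak type constant is at most $\cW(N)$ and apply Theorem \ref{T1}.
\end{proof}

\end{document}
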